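\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbb B}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Real}{\operatorname{Re}}

\parskip=\smallskipamount

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The topology of $q$-complete manifolds]{Complex tangencies on attaching spheres\protect\\ and the topology of $q$-complete manifolds}
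\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for $2\le q\le n-1$, a complex $n$-manifold is isotopic to a $q$-complete open subset of itself if and only if it has a Morse exhaustion with all indices at most $n+q-1$. A compact domain $W$ is isotopic to a $q$-complete domain if and only if $(W,\partial W)$ is $(n-q)$-connected. This extends Eliashberg's existence theorem for Stein domains to all values of $q$.
\end{abstract}
\maketitle
\pagestyle{plain}

\section{Introduction}

Let $(X,J)$ be a complex manifold of dimension $n$. A smooth real function on $X$ is \emph{$q$-convex} if its Levi form has at least $n-q+1$ positive eigenvalues at every point, and $X$ is \emph{$q$-complete} if it carries a $q$-convex exhaustion \cite{AG}. A smoothly bounded compact domain $W\subset X$ is \emph{$q$-complete} if it has a defining function which is $q$-convex on a neighbourhood of $W$. The $1$-complete manifolds are the Stein manifolds.

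Morse theory restricts the topology of these manifolds. A nondegenerate critical point of a $q$-convex function has index at most $n+q-1$. This underlies the vanishing theorems of Andreotti and Frankel \cite{AF} for $q=1$ and of Sorani \cite{Sorani} in general. Dually, a $q$-complete domain $W$ is obtained from $\partial W$ by attaching cells of dimension at least $n-q+1$, so the pair $(W,\partial W)$ is $(n-q)$-connected.

The converse is known at both ends of the range. For $q=1$ and $n\ge3$, Eliashberg \cite{Eliashberg} showed that a domain built from handles of index at most $n$ is isotopic to a Stein domain (see also \cite{CE,FK,Gompf}). For $q=n$, Greene and Wu \cite{GW} showed that every connected noncompact complex manifold is $n$-complete.

For $1<q<n$, constructions were available in special situations. Thin tubes around a closed submanifold with no complex tangent $q$-planes are $q$-complete, as in the work of Harvey and Lawson on free submanifolds \cite{HL}, but characteristic classes may force such planes to occur. Slapar \cite{Slapar1,Slapar2} overcame this for closed submanifolds of real codimension two, whose complex points are isolated, and obtained bases of $(n-1)$-complete neighbourhoods after an isotopy. Forstneri\v c, Smrekar and Sukhov \cite{FSS} constructed $q$-complete handlebodies at critical points of a function which is already $q$-convex. To our knowledge, it has remained open whether the bound on the indices is the only obstruction.

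In this paper, we show that it is.

\begin{theorem}\label{thm:main}
Let $X$ be a complex manifold of dimension $n$, and let $2\le q\le n-1$. The following are equivalent.
\begin{enumerate}
\item[(i)] $X$ has a Morse exhaustion with all indices at most $n+q-1$.
\item[(ii)] There is a smooth isotopy of embeddings $F_t:X\hookrightarrow X$, $t\in[0,1]$, such that $F_0$ is the identity and $F_1(X)$ is $q$-complete.
\item[(iii)] $X$ is diffeomorphic to a $q$-complete manifold.
\end{enumerate}
\end{theorem}

In particular, $F_t^*J$ joins $J$ to a $q$-complete structure through integrable complex structures. The Morse function may have infinitely many critical points. For compact domains, the criterion is homotopy theoretic.

\begin{theorem}\label{thm:domain}
Let $2\le q\le n-1$, and let $W$ be a connected compact domain with nonempty smooth boundary in a complex $n$-manifold. Then $W$ is ambiently isotopic to a $q$-complete domain if and only if $(W,\partial W)$ is $(n-q)$-connected.
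\end{theorem}

This is a complex counterpart of the theorem of Lawson and Michelsohn on mean convex domains \cite{LM}. It applies to a tubular neighbourhood of any closed submanifold of dimension at most $n+q-1$. Applied to the complement of a coordinate ball, it gives the following.

\begin{corollary}
Every simply connected compact complex manifold of dimension $n\ge3$ contains a smoothly embedded closed $2n$-ball with $(n-1)$-complete complement.
\end{corollary}

The proof adapts the method by which Slapar and Strle \cite{SS} embedded $S^4$ in $\C^4$ without elliptic points. They prescribe the complex tangencies by a tubular model, choose the model so that one integer obstruction vanishes, and exclude all other tangencies by a relative $h$-principle. We apply this scheme to the attaching sphere of a handle of index $n+q-1$. The obstruction is now the degree of a Gauss map, and it selects an elliptic or a hyperbolic model according to the parity of the index. Since the sphere must remain in a real hypersurface, the differential relation is not ample, and we have to prove the required $h$-principle.

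We obtain a stronger kind of convexity. Fix any Hermitian metric on $X$ and write $d^cu=-du\circ J$. For a complex $q$-plane $E$ with unitary basis $e_1,\dots,e_q$, put
\[\Delta_Eu=\sum_{i=1}^q dd^cu(e_i,Je_i).\]
Adapting the terminology of \cite{GR}, we call $u$ \emph{hyper-$q$-convex} if $\Delta_Eu>0$ for all $E$, and define \emph{hyper-$q$-complete} manifolds and domains accordingly. Such functions are $q$-convex. They are preserved by regularized maxima and by composition with convex functions having positive derivative. The sets constructed in both theorems are hyper-$q$-complete for the given metric.

In any smooth local coordinates,
\begin{equation}\label{eq:hess}
dd^cu(v,Jv)=\Hess u(v,v)+\Hess u(Jv,Jv)+O(|du|\,|v|^2).
\end{equation}
A real subspace $P\subset T_xX$ is \emph{generic} if $P+JP=T_xX$, or equivalently if $\dim_\C(P\cap JP)=\dim_\R P-n$. For subspaces $F,P$, let
\[\delta(F,P)=\max\{\dist(v,P):v\in F,\ |v|=1\}.\]
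Throughout, $2\le q\le n-1$ and
\[k=n+q-1,\qquad p=2n-k=n-q+1\ge2.\]

\section{A model for the attaching sphere and its formal extension}\label{sec:model}

Let $W$ be a hyper-$q$-complete domain with hyper-$q$-convex defining function $\rho$. Put
\[Y=\partial W,\qquad \alpha=d^c\rho|_{TY},\qquad \xi=\ker\alpha=TY\cap JTY.\]
Fix a sublevel set $K$ of $\rho$ at a negative level. We shall replace $(W,\rho)$ several times, usually without changing notation. A new pair $(W',\rho')$ \emph{preserves $K$} if $\rho'-\rho$ is constant on $K$ and $K$ is the sublevel set of $\rho'$ at the correspondingly shifted, still negative, level. In Sections~\ref{sec:model}--\ref{sec:nbhd}, isotopies of $X$ have compact support and fix $K$ pointwise.

A disc $M\subset X\setminus\Int W$ is \emph{attached} to $W$ if it meets $Y$ transversely and precisely along $\partial M$. We call it \emph{admissible} if
\begin{enumerate}
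\item[(A1)] no tangent space of $M$ contains a complex $q$-plane;
\item[(A2)] there is a constant $C$ such that
\[\bigl\|\alpha|_{T_x\partial M}\bigr\|\le C\,\delta(F,T_x\partial M)\]
for all $x\in\partial M$ and all complex $(q-1)$-planes $F\subset T_xX$.
\end{enumerate}
Condition (A2) does not depend on the metric or on $\rho$. It is automatic near a point where $T_x\partial M$ contains no complex $(q-1)$-plane. Proposition~\ref{prop:handle}, whose proof is independent of this section and the next, shows that a thin handle with admissible core can be added to $W$ without losing hyper-$q$-completeness. Our task is thus to make the core admissible.

To treat all indices together, we thicken an attached disc of dimension $j$, $1\le j\le k$, to an embedded $k$-manifold
\[D\cong\B^j\times\B^{k-j},\qquad S=D\cap W=D\cap Y\cong\partial\B^j\times\B^{k-j},\]
transverse to $Y$. Where necessary, $D$ is extended slightly beyond its boundary. If $j<k$, put $\Sigma=\varnothing$. If $j=k$, we prescribe a locus $\Sigma\subset S$ by the following model.

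Let $\gamma=0$ if $k$ is odd and $\gamma=1$ if $k$ is even. For $(z,w)\in\C^{q-1}\times\C^p$, put
\begin{equation}\label{eq:model}
\rho_*(z,w)=|z|^2+|w|^2+2\gamma\Real z_1^2+|z|^4-1,\qquad W_*=\{\rho_*\le0\}.
\end{equation}
The function $\rho_*$ is a strictly plurisubharmonic exhaustion. Its derivative along the radial vector field equals $2+2|z|^4$ on $\partial W_*$, so $W_*$ is a star-shaped ball. Set
\[V=\C^{q-1}\times\R^p,\quad H=\C^{q-1}\times\{0\},\quad S_*=V\cap\partial W_*,\quad \Sigma=S_*\cap\{z=0\}.\]
Then $S_*$ is a $(k-1)$-sphere, and $\Sigma$ is a sphere of codimension $2q-2\ge2$ in $S_*$. With $Lz=(z_1+2\gamma\bar z_1,z_2,\dots,z_{q-1})$, we have
\begin{equation}\label{eq:gradient}
\tfrac12\nabla\rho_*=(Lz+2|z|^2z,\,w),\qquad |Lz|\ge|z|,\qquad \operatorname{sign}{\det}_\R L=(-1)^\gamma.
\end{equation}

\begin{lemma}\label{lem:model}
The tangent spaces of $S_*$ are generic where $0<|z|\le1/2$, and $S_*\subset\partial W_*$ satisfies the inequality in \textup{(A2)}.
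\end{lemma}

\begin{proof}
A hyperplane in $V$ is generic exactly when it does not contain $H$. Hence the first assertion follows from~\eqref{eq:gradient}.

We use the Euclidean metric. Along $V$, the gradient of $\rho_*$ lies in $V$, so $\|d^c\rho_*|_V\|=\|d\rho_*|_H\|$. Let $F$ be a complex $(q-1)$-plane and put $\varepsilon=\delta(F,T_xS_*)$. For a unit vector $v\in F$, both $v$ and $iv$ are within $\varepsilon$ of $V$, whence $\delta(F,H)\le2\varepsilon$. Since $F$ and $H$ have equal dimension, $\delta(H,F)=\delta(F,H)$. Therefore $\delta(H,T_xS_*)\le3\varepsilon$ and $\|d\rho_*|_H\|\le3\varepsilon\|d\rho_*\|$.
\end{proof}

\begin{remark}
For $q=2$, the number $\gamma$ is the Bishop invariant of $S_*$ along $\Sigma$. The tangencies are thus elliptic for odd $k$ and hyperbolic for even $k$. They cannot in general be avoided: for odd $k$, the form $\alpha$ restricted to any $(k-1)$-sphere in $Y$ has a zero, and the sphere is not generic there.
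\end{remark}

Fix a closed $(k-1)$-disc $B\subset S_*$ containing $\Sigma$ in its interior.

\begin{lemma}\label{lem:insert}
Let $j=k$. After an isotopy of $X$ taking $W$ to a hyper-$q$-complete domain which preserves $K$, there is a holomorphic chart in which the pair $(W,D)$ coincides with $(W_*,V\setminus\Int W_*)$ near $B$.
\end{lemma}

\begin{proof}
Choose a small coordinate ball $U$, disjoint from $K\cup D$, centred on the component of $Y$ containing $S$. Place a small affine copy of $W_*$ in $U\setminus W$, with a small multiple of $\rho_*$ as its defining function. Join $Y$ to $\partial W_*\setminus S_*$ by an attached arc in $U$. An arc is admissible, so Proposition~\ref{prop:handle} gives a hyper-$q$-complete boundary connected sum of $W$ and $W_*$ which preserves $K$. It is the image of $W$ under an isotopy supported in $U$.

The spheres $S$ and $S_*$ now lie in the same boundary component. By the disc theorem \cite[Chapter~8]{Hirsch}, an isotopy of that component moves a disc in $S$ onto a neighbourhood of $B$ in $S_*$. Extend it to an isotopy of $X$ preserving the domain. Near $B$, both $D$ and $V$ are then transverse to the boundary and have the same trace on it. Uniqueness of collars gives a further isotopy after which they agree outside the domain near $B$.
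\end{proof}

We assume from now on that this has been done when $j=k$. Call $D$ \emph{regular} if $T_xD$ is generic for all $x\in D$ and $T_xS$ is generic for all $x\in S\setminus\Sigma$. The maximal complex subspaces of these spaces then have dimensions $q-1$ and $q-2$. By Lemma~\ref{lem:model}, \emph{if $D$ is regular and agrees with the model near $\Sigma$, then its core $\B^j\times\{0\}$ is admissible}.

A \emph{formal solution} is a smooth path $G_t$, $t\in[0,1]$, of real bundle automorphisms of $TX|_D$ such that
\begin{enumerate}
\item[(F1)] $G_0=I$, $G_t=I$ near $\Sigma$, and $G_t(TY)=TY$ along $S$;
\item[(F2)] $G_1(T_xD)$ is generic for $x\in D$, and $G_1(T_xS)$ is generic for $x\in S\setminus\Sigma$.
\end{enumerate}

\begin{lemma}\label{lem:formal}
A formal solution exists.
\end{lemma}

\begin{proof}
Suppose first that $j=k$. The disc $D$ deformation retracts onto a small closed neighbourhood $B'$ of $B$. Hence the trivialization of $TX|_{B'}$ given by the chart extends over $D$ to a complex trivialization $A_0$, and also to a real trivialization $A_1$ with $A_1(TD)=V$. For the same reason, these are joined by real trivializations $A_t$ which agree on $B'$.

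For $x\in S$, let $\nu(x)\in V$ be the unit normal to $A_1(T_xS)$ which points out of $D$. Orient $D$ by $A_1$, and $S$ as its boundary. By the Poincar\'e--Hopf theorem, $\nu:S\to S^{k-1}$ has degree $\chi(D)=1$. On $B$ it equals $-\nabla\rho_*/|\nabla\rho_*|$.

Identify $S$ with $S_*$ by a diffeomorphism which is the identity on $B$. Since $D$ lies outside $W_*$, the orientation of $S$ is opposite to that of $\partial(V\cap W_*)$. Let $\chi(z)\in[0,1]$ be a cutoff function equal to one near zero and supported in $|z|<1/2$. Define $\nu':S\to S^{k-1}$ by normalizing
\[-\bigl(Lz+2\chi(z)|z|^2z,\,w\bigr).\]
By~\eqref{eq:gradient}, the $H$-component of $\nu'$ vanishes precisely on $\Sigma$, and $\nu'=\nu$ on a closed tube $U$ around $\Sigma$ in $S$. Deforming $\chi$ linearly to zero, we find
\begin{equation}\label{eq:degree}
\deg\nu'=-(-1)^{k+\gamma}=1.
\end{equation}
The only obstruction to a homotopy from $\nu$ to $\nu'$ fixed on $U$ lies in $H^{k-1}(S,U;\Z)$. As $\Sigma$ has codimension at least two, this group is $H^{k-1}(S;\Z)$, and the obstruction is the difference of the degrees. It vanishes by~\eqref{eq:degree}.

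If $j<k$, take any complex trivialization $A_0$ and any real trivialization $A_1$ with $A_1(TD)=V$ inducing the same orientation of $TX$. They are joined by a path $A_t$, since $D$ is contractible. The map $\nu$ is defined as before. Since $S\simeq S^{j-1}$, it is homotopic to a constant map $\nu'$ with value in $H$.

In either case, lift the homotopy to maps $Q_t:S\to\SO(V)$ with $Q_0=I$, $Q_1\nu=\nu'$, and $Q_t=I$ near $\Sigma$. Extend $Q_t$ over $D$ by cutting off the parameter $t$ in a collar, and let it act trivially on $V^\perp$. Put $A_{1+t}=Q_tA_1$ and $G_t=A_0^{-1}A_{2t}$, reparametrized so as to be smooth. Then
\[G_1(T_xD)=A_0^{-1}(V),\qquad G_1(T_xS)=A_0^{-1}\bigl(V\cap\nu'(x)^\perp\bigr),\]
which gives (F2).

Finally, $\GL(n,\C)$ acts transitively on nonzero real covectors. Homotopy lifting gives complex-linear automorphisms $U_t$ along $S$ with $d\rho\circ U_t=d\rho\circ G_t^{-1}$, equal to $I$ for $t=0$ and near $\Sigma$. Extend them over $D$ as above. The path $U_tG_t$ satisfies both (F1) and (F2).
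\end{proof}

\section{The relative $h$-principle along the boundary}\label{sec:hprinciple}

Call a formal solution \emph{horizontal} if $G_t(\xi)=\xi$ along $S$. We first use the nonintegrability of $\xi$ to obtain a horizontal solution, and then apply convex integration in the directions of $\xi$. The next lemma is a variant of Nash's twisting construction \cite{Nash}, combined with the familiar generation of Lie brackets by oscillating flows.

\begin{lemma}\label{lem:twist}
Let $g,h$ be smooth functions on $Y$ such that $dg\wedge\alpha\wedge d\alpha\ne0$ on $\supp h$. There is an isotopy $\phi_t$ of $Y$, $t\in[0,1]$, supported in any given neighbourhood of $\supp h$, such that $\phi_t^*\alpha$ is uniformly as close as desired to $\alpha+t^2h\,dg$.
\end{lemma}

\begin{proof}
Near $\supp h$, the intersection $\xi\cap\ker dg$ is a vector bundle on which $d\alpha$ vanishes nowhere. A partition of unity gives finitely many sections $U_i,V_i$ of it, supported near $\supp h$, with $\sum_i d\alpha(U_i,V_i)=h$. Near their supports, choose a vector field $R$ with $\alpha(R)=1$ and $dg(R)=0$. Put
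\[Z_\theta=\sum_{i\ge1}\sqrt{2/i}\,\bigl(U_i\cos i\theta+V_i\sin i\theta\bigr),\qquad
b(\cdot,\theta)=\tfrac12\,d\alpha(Z_\theta,\partial_\theta Z_\theta).\]
The mean of $b$ over $\theta\in[0,2\pi]$ is $h$. Hence $\beta(\cdot,\theta)=\int_0^\theta(h-b)$ is periodic in $\theta$.

Let $\Phi(y,\theta,s)$ be the time-$s$ flow of $Z_\theta$. Since $\alpha(\partial_s\Phi)=0$ and $\partial_\theta\Phi=s\,\partial_\theta Z_\theta+O(s^2)$, we have
\[\partial_s\bigl(\alpha(\partial_\theta\Phi)\bigr)=d\alpha(\partial_s\Phi,\partial_\theta\Phi)=2sb+O(s^2).\]
Thus $\alpha(\partial_\theta\Phi)=s^2b+O(s^3)$. For large $\lambda$, put $\psi_t(y)=\Phi(y,\lambda^2g(y),t/\lambda)$. Since $dg(Z_\theta)=0$, this is the flow of the vector field $\lambda^{-1}Z_{\lambda^2g}$, and in particular an isotopy. Moreover,
\[\psi_t^*\alpha=\alpha+t^2\,b(\cdot,\lambda^2g)\,dg+O(\lambda^{-1}).\]
Let $\psi'_t$ be the flow of $\beta(\cdot,\lambda^2g)R$ for time $t^2/\lambda^2$. It preserves $g$, moves points by $O(\lambda^{-2})$, and in local coordinates satisfies
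\[d\psi_t'=I+t^2\bigl(h-b(\cdot,\lambda^2g)\bigr)R\otimes dg+O(\lambda^{-2}).\]
Consequently, $(\psi_t\circ\psi'_t)^*\alpha=\alpha+t^2h\,dg+O(\lambda^{-1})$.
\end{proof}

Fix a formal solution $G_t$ and a compact neighbourhood $\Sigma'$ of $\Sigma$ in $S$ near which $G_t=I$. If $j<k$, take $\Sigma'=\varnothing$. A \emph{convex isotopy} is an isotopy $\phi_t$ of $X$, equal to the identity near $\Sigma'$, such that $\rho_t=\rho\circ\phi_t^{-1}$ is hyper-$q$-convex near $\phi_t(W)$ for every $t$. An isotopy of $Y$ fixed near $\Sigma'$ extends through a collar to a convex isotopy with $\rho_t=\rho$. Fix also functions $g_1,\dots,g_l$ on $Y$ whose differentials span $T^*Y$.

\begin{lemma}\label{lem:position}
Let $Z\subset S\setminus\Sigma'$ be compact, and let $g$ be a smooth function on $Y$. One can achieve $dg\wedge\alpha\wedge d\alpha\ne0$ on $Z$ by
\begin{enumerate}
\item[(a)] an arbitrarily $\mathcal C^\infty$-small isotopy of $Y$, fixed near $\Sigma'$;
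\item[(b)] an arbitrarily $\mathcal C^\infty$-small change of $g$;
\item[(c)] a convex isotopy having the $1$-jet of the identity along $S$.
\end{enumerate}
Here $S$, $Z$ and $g$ are transported by the isotopies, and $\alpha$ is computed from the new defining function.
\end{lemma}

\begin{proof}
Suppose first that $p\ge3$. The Levi form of $\rho$ has at least $p-1\ge2$ positive eigenvalues on $\xi$, so $d\alpha|_\xi$ has real rank at least four. A covector $\beta$ therefore satisfies $\beta\wedge\alpha\wedge d\alpha=0$ only if $\beta\in\R\alpha$. These covectors form a submanifold of $T^*Y|_S$ of dimension $k$, which is less than the rank $2n-1$ of this bundle. The map
\[S\times\R^l\longrightarrow T^*Y|_S,\qquad (y,c)\longmapsto d\Bigl(g+\sum c_ig_i\Bigr)_y,\]
is a submersion. By Sard's theorem, almost every $c$ avoids that submanifold. Thus (b) suffices.

Now let $p=2$, so that $\dim S=2n-3$. A nongeneric $(2n-3)$-plane in $T_yY$ is either a hyperplane in $\xi_y$ or the intersection of $T_yY$ with a complex hyperplane other than $\xi_y$. These families have dimensions $2n-3$ and $2n-2$ in a Grassmannian of dimension $4n-6$. By jet transversality, after (a) the nongeneric points of $S$ near $Z$ lie in submanifolds of dimension at most one.

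Let $\sigma$ be the squared distance to $S$, and put $\omega=dd^c\sigma|_{TY}$. By~\eqref{eq:hess}, the Levi form of $\sigma$ along $S$ is nonnegative with kernel $TS\cap JTS$. Hence $\omega|_\xi$ has real rank four at generic points of $S$ and two at the others. Locally choose sections $U,V$ of $\xi$ with $\omega(U,V)\ne0$. Contraction with them shows that every $\beta$ with $\beta\wedge\alpha\wedge\omega=0$ lies in the span of $\alpha,\iota_U\omega,\iota_V\omega$. Over a neighbourhood of $Z$, such covectors are therefore covered by countably many submanifolds of dimension at most $\max(k,4)<2n-1$. As before, after (b) we have $dg\wedge\alpha\wedge\omega\ne0$ on $Z$. Fix $m>0$ so large that
\begin{equation}\label{eq:rank}
dg\wedge\alpha\wedge(d\alpha+m\omega)\ne0\quad\text{on }Z.
\end{equation}

Let $\chi\ge0$ be a cutoff function equal to one near $Z$ and supported close to $Z$. Let $\tau:\R\to[0,1]$ be smooth, equal to one on $(-\infty,-2]$ and to zero on $[-1,\infty)$. Put
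\[f=m\,\chi\,\sigma\,\tau(\lambda^{-1}\log\sigma).\]
Since $|d\sigma|^2=O(\sigma)$, as $\lambda\to\infty$ we have $f\to0$ in $\mathcal C^1$ and $dd^cf=m\chi\tau\,dd^c\sigma+o(1)$. The support of $f$ shrinks into $S$, so its Levi form is bounded below by $-o(1)$. For large $\lambda$, all the functions $\rho_t=\rho+tf$, $t\in[0,1]$, are thus hyper-$q$-convex defining functions.

The flow $\phi_t$ of $-f\nabla\rho_t/|\nabla\rho_t|^2$ satisfies $\rho_t\circ\phi_t=\rho$. It has the $1$-jet of the identity along $S$, where $f$ vanishes to second order. Along $Z$, it leaves $\alpha$ and $dg$ unchanged and replaces $d\alpha$ by $d\alpha+m\omega$. The conclusion follows from~\eqref{eq:rank}.
\end{proof}

\begin{proposition}\label{prop:horizontal}
After a convex isotopy of $(W,D)$, there is a horizontal formal solution.
\end{proposition}

\begin{proof}
A convex isotopy $\phi_t$ determines the sections $a_t=(\phi_t^*d^c\rho_t)|_{TY}$ of $T^*Y|_S$. We claim that $a_t$ can be made uniformly as close as desired to $\alpha_t=\alpha\circ G_t$.

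Write $\alpha_t=\alpha+\sum_i h_{i,t}\,dg_i$, where the functions $h_{i,t}$ on $S$ vanish near $\Sigma'$ and for $t=0$. Subdivide $[0,1]$ finely and change one coefficient at a time. This approximates the path $\alpha_t$ by a finite succession of small increments $h\,dg$, with $h=0$ near $\Sigma'$.

Suppose that the earlier increments have been realized by a convex isotopy ending at $\phi$. Apply Lemma~\ref{lem:position} in $\phi(Y)$ to $g\circ\phi^{-1}$ and $Z=\phi(\supp h)$. Extend the transported function $h$ to the resulting hypersurface, with support close to $Z$, and apply Lemma~\ref{lem:twist}. Each small error is chosen after the preceding diffeomorphisms have been fixed, so its pullback to $T^*Y|_S$ can be made arbitrarily small. Step (c) of Lemma~\ref{lem:position} does not change $a_t$. This realizes the next increment with arbitrarily small error and proves the claim.

Let $R$ be a section of $TY|_S$ with $\alpha(R)=1$. Replace $G_t$ by $G_t+R\otimes(a_t-\alpha_t)$, where the correction is zero on $TY^\perp$ and is extended over $D$ through a fixed collar. The correction vanishes near $\Sigma'$, and (F2) is an open condition on the compact sets $D$ and $\overline{S\setminus\Sigma'}$. If the approximation is close enough, $G_t$ is still a formal solution, and now $\alpha\circ G_t=a_t$ on $TY|_S$.

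Choose complex-linear isomorphisms $P_t:TX|_D\to TX|_{\phi_t(D)}$ covering $\phi_t$, equal to $I$ for $t=0$ and near $\Sigma$. As at the end of the proof of Lemma~\ref{lem:formal}, we may arrange that $d\rho_t\circ P_t=d\rho$ along $S$. Then also $d^c\rho_t\circ P_t=d^c\rho$ there. Hence $T_t=P_t^{-1}d\phi_t$ preserves $TY$ along $S$ and satisfies $\alpha\circ T_t=a_t$. It follows that $G_tT_t^{-1}$ preserves $TY$ and $\alpha$. Put
\[G'_t=P_1G_tT_t^{-1}P_1^{-1}.\]
Since $G_1'\circ d\phi_1=P_1G_1$ and $P_1$ is complex linear, $G'_t$ is a horizontal formal solution along $\phi_1(D)$.
\end{proof}

We shall need the relative form of the fundamental lemma of convex integration; see \cite[\S2.4]{Gromov} and \cite[Chapters~2--3]{Spring}.

\begin{enumerate}
\item[(L)] Let $O$ be a manifold, and let $\Omega\subset O\times\R^p$ be open, with connected fibres $\Omega_x$ whose convex hulls contain zero. Suppose that $\Omega$ has a smooth compactly supported section. Then there is a smooth compactly supported map $\ell:O\times\R/\Z\to\R^p$ with $\ell(x,\theta)\in\Omega_x$ and $\int_0^1\ell(x,\theta)\,d\theta=0$.
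\end{enumerate}

In the next two statements, isotopies of $D$ keep $S$ in $Y$, keep $D\setminus S$ outside $W$, and preserve transversality. They therefore extend to isotopies of $X$ preserving $W$. The terms generic and regular are also used with respect to almost complex structures.

\begin{lemma}\label{lem:graph}
Let $J'$ be an almost complex structure near $D$ with $J'\xi=\xi$. Let $O\subset D\setminus\Sigma$ be open, and let $N\subset TX|_O$ be a complement to $TD$ which is contained in $\xi$ along $S\cap O$. Let $b:TD\to N$ be a bundle map with compact support in $O$, extended by zero. Suppose that
\[(I+b)(T_xD),\quad x\in D,\qquad\text{and}\qquad(I+b)(T_xS),\quad x\in S\setminus\Sigma,\]
are $J'$-generic. Then an arbitrarily $\mathcal C^0$-small isotopy, supported in $O$, makes $D$ regular for $J'$.
\end{lemma}

\begin{proof}
Write $b$ as a finite sum of terms $v\otimes dg$, where $g$ is a function on $D$ and $v$ is a section of $N$ with compact support in a set over which $N$ is trivial. We argue by induction on the number of terms. If there are none, $D$ is already regular.

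Let $b=v_0\otimes dg+b'$. For $x\in O$, let $(P,T)=(T_xS,T_xY)$ if $x\in S$, and $(P,T)=(T_xD,T_xX)$ otherwise. Define
\[\Omega_x=\{v\in N_x:(I+b'+v\otimes dg)(P)\text{ is $J'$-generic}\}.\]
At points of $S$, the condition for $T_xS$ implies that for $T_xD$. Since $S$ is closed, $\Omega$ is open in $N$. It contains the section $v_0$.

We claim that $\Omega_x$ is either $N_x$ or the complement of an affine subspace of codimension two. If $dg|_P=0$, then $\Omega_x=N_x$. Otherwise, put $\Lambda=(I+b')(P\cap\ker dg)$ and $w=(I+b')e$, where $e\in P$ and $dg(e)=1$. Then
\[T=\Lambda\oplus\R w\oplus N_x,\qquad \Omega_x=\{v:\Lambda+\R(w+v)\text{ is $J'$-generic}\}.\]
If $\Lambda$ is $J'$-generic, again $\Omega_x=N_x$. If not, $\Lambda+J'\Lambda$ is a complex hyperplane, because $\Omega_x$ is nonempty. Let $\pi:T_xX\to\R^2$ be the quotient map by this hyperplane, so that $\Omega_x=\{v:\pi(w+v)\ne0\}$.

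If $\pi|_T$ is not onto, then $T=T_xY$ and $\ker\pi=\xi_x\supset N_x$, so $\Omega_x=N_x$. If $\pi|_T$ is onto but $\pi|_{N_x}$ is not, then $\pi(w)\notin\pi(N_x)$, with the same conclusion. If $\pi|_{N_x}$ is onto, the complement of $\Omega_x$ has codimension two. This proves the claim.

Take loops $\ell$ from (L), and define
\[f_\lambda(x)=\exp_x\Bigl(\frac1\lambda\int_0^{\lambda g(x)}\ell(x,\theta)\,d\theta\Bigr),\]
using a Riemannian metric which is a product near $Y$. For large $\lambda$, this parametrizes the graph of a small section of $N$ in a tubular neighbourhood. It is therefore an embedding, isotopic to the inclusion in the required sense. By parallel transport for a connection which preserves $TY$ and $\xi$ along $Y$, identify $T_{f_\lambda(x)}X$ with $T_xX$. Then
\[df_\lambda+b'=I+b'+\ell(x,\lambda g(x))\otimes dg+O(\lambda^{-1}),\]
with no error outside the support of $\ell$. By compactness, for large $\lambda$ the manifold $f_\lambda(D)$, the transported bundle $N$, and the map $b'\circ df_\lambda^{-1}$ satisfy the hypotheses of the lemma with one term fewer.
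\end{proof}

\begin{proposition}\label{prop:regular}
If there is a horizontal formal solution, then $D$ can be made regular by an isotopy fixed near $\Sigma$.
\end{proposition}

\begin{proof}
We proceed by small rotations, as is usual for directed embeddings \cite[\S19.4]{EM}. Extend $G_t$ to a compact neighbourhood $U$ of $D$, keeping it equal to $I$ for $t=0$ and near $\Sigma$, and preserving $TY$ and $\xi$ along $Y\cap U$. Put $J_t=G_t^{-1}JG_t$. Then $J_t\xi=\xi$, $J_0=J$, and $D$ is regular for $J_1$. The map $T_{s,t}=G_s^{-1}G_t$ takes $J_t$-generic subspaces to $J_s$-generic ones.

Choose $\eta>0$, with $1/\eta$ an integer, such that $\|T_{s,t}-I\|<1/2$ on $U$ whenever $|s-t|\le\eta$. For such $s,t$ and every subspace $P$,
\begin{equation}\label{eq:small}
T_{s,t}(P)\cap P^\perp=0.
\end{equation}
It suffices to show that if $D\subset\Int U$ is regular for $J_t$, then a $\mathcal C^0$-small isotopy fixed near $\Sigma$ makes it regular for $J_{t-\eta}$.

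Along $S\setminus\Sigma$, genericity gives $TS\not\subset\xi$. The orthogonal complement $N$ of $TS\cap\xi$ in $\xi$ is therefore a bundle of rank $p$. Since $T_{s,t}(TD)\cap\xi=T_{s,t}(TS\cap\xi)$, equation~\eqref{eq:small} shows that $N$ is complementary to $T_{s,t}(TD)$ for all $s\in[t-\eta,t]$. Extend $N$, with this property, to a neighbourhood $O$ of $S\setminus\Sigma$ in $D\setminus\Sigma$.

Choose a smooth function $s:U\to[t-\eta,t]$ equal to $t-\eta$ near $Y$ and to $t$ outside a thin collar of $Y$. If the collar is thin enough, $T_{s(x),t}=I$ on $D$ outside a compact subset of $O$. The spaces $T_{s(x),t}(T_xD)$ are the graphs of a map $b:TD\to N$. Intersecting with $TY$, we see that $T_{s(x),t}(T_xS)=(I+b)(T_xS)$ on $S$. Lemma~\ref{lem:graph} makes $D$ regular for the structure $x\mapsto J_{s(x)}$.

The map $T_{t-\eta,s(x)}$ is the identity near $Y$. By~\eqref{eq:small}, we may apply Lemma~\ref{lem:graph} to the new $D$, with $O=D\setminus S$ and $N=TD^\perp$. This makes $D$ regular for $J_{t-\eta}$.
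\end{proof}

\section{$q$-complete neighbourhoods}\label{sec:nbhd}

In this section, $M$ is an admissible disc attached to $W$. The letters $c$ and $C$ denote positive constants depending only on $M$, $\rho$ and the metric. Admissibility is used through the following estimate.

\begin{lemma}\label{lem:linear}
Let $x\in\partial M$, let $\theta\perp T_xM$ be a unit vector with dual covector $\theta^*$, and let $a,b\ge0$ satisfy $a^2+b^2=1$. For every complex $q$-plane $E\subset T_xX$,
\[b\le C\varepsilon,\qquad\text{where}\quad
\varepsilon=\delta(E,T_xM+\R\theta)+\bigl\|(a\,d\rho+b\,\theta^*)|_E\bigr\|.\]
\end{lemma}

\begin{proof}
We may assume that $\varepsilon$ is small. By (A1) and compactness, $\delta(E,T_xM)$ is bounded below. Hence $\|\theta^*|_E\|\ge c$. The inequality $cb\le\varepsilon+a\|d\rho\|$ then bounds $a$ from below.

If $v\in E\cap\ker\theta^*$, then $\dist(v,T_xM)\le\varepsilon|v|$ and $|d\rho(v)|\le\varepsilon|v|/a$. Since $M$ is transverse to $Y$, this gives
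\begin{equation}\label{eq:near}
\dist(v,T_x\partial M)\le C\varepsilon|v|.
\end{equation}
The real hyperplane $E\cap\ker\theta^*$ of $E$ contains a complex $(q-1)$-plane, so (A2) yields $\|d^c\rho|_{T_x\partial M}\|\le C\varepsilon$. It also contains a vector $e$ with $\theta^*(Je)=1$ and $|e|\le C$. By~\eqref{eq:near}, $|d\rho(Je)|=|d^c\rho(e)|\le C\varepsilon$. Therefore
\[b=(a\,d\rho+b\,\theta^*)(Je)-a\,d\rho(Je)\le C\varepsilon.\qedhere\]
\end{proof}

\begin{proposition}\label{prop:handle}
By adding to $W$ a thin tube around $M$ and rounding the corner, one obtains a hyper-$q$-complete domain $W'$ which preserves $K$ and agrees with $W$ outside any given neighbourhood of $M$.
\end{proposition}

\begin{proof}
Let $r$ be the distance to $M$, after extending $M$ slightly into $W$. In Fermi coordinates $(x,y)$, we have $r=|y|$. Where $r>0$, put $P=\{v:dy(v)\in\R y\}$. The Hessian of $|y|$ and~\eqref{eq:hess} give
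\begin{equation}\label{eq:r}
\Delta_Er\ge c\,\frac{\delta(E,P)^2}{r}-C.
\end{equation}
If $E\subset\ker dr$ and $r$ is small, then $\delta(E,P)\ge c$ by (A1). Thus $\Delta_Er>0$ on complex $q$-planes tangent to a thin tube.

We join $Y$ to such a tube by the hypersurface $\{(r,\rho)\in\Gamma\}$, where $\Gamma$ is a plane curve starting at $(r_0,0)$, with $r_0$ small. Its unit tangent is $(-a,b)=(-\cos\vartheta,\sin\vartheta)$, the angle $\vartheta$ increases from $0$ to $\pi/2$, and its curvature $\kappa$ vanishes near both ends. We require that, along $\Gamma$,
\begin{equation}\label{eq:curve}
r>0,\qquad 0\le\rho\le7r_0b,\qquad 0\le\kappa\le\mu\Bigl(1+\frac{b^3}{r}\Bigr),
\end{equation}
where $\mu\in(0,1)$ will be chosen independently of $r_0$. The cubic term is the one familiar from the Stein case \cite[Chapter~4]{CE}. We construct $\Gamma$ by the bending procedure of Gromov and Lawson \cite{GL}.

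Along a first arc of length $r_0/2$, bend with $\kappa\le\mu$ to an angle $\vartheta_0\in(0,1/2)$. Put $\mu_0=\mu\sin^3\vartheta_0$. Continue straight until $r=\mu_0r_0$, which takes length at most $2r_0$. Then repeat the following step. From a point where $r=r'$, follow an arc of length $r'/2$, with $0\le\kappa\le\mu_0/r'$ and $\kappa=0$ near its ends, which turns through the angle $\mu_0/4$, or less in the last step. The angle $\pi/2$ is reached at a positive value of $r$ after at most $2\pi/\mu_0+1$ steps, of total length at most $4r_0$. Hence $\Gamma$ has length less than $7r_0$. Since $b$ is nondecreasing, \eqref{eq:curve} holds.

Continue $\Gamma$ by a horizontal and a vertical ray, and let $W'$ be the resulting domain. On the rounded part of its boundary, use the defining function $\psi=\Psi(r,\rho)$, where $\Psi$ is the signed distance to the curve. There $d\psi=a\,d\rho+b\,dr$, and the second derivatives of $\Psi$ are bounded by $\kappa$.

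Let $E\subset\ker d\psi$ be a complex $q$-plane at a point of this part. The point lies within $C(r+\rho)$ of some $x\in\partial M$. In a local unitary frame, $P$, $dr$ and $d\rho$ are within $C(r+\rho)$ of $T_xM+\R\theta$, $\theta^*$ and $d\rho_x$, for a suitable unit normal $\theta$. Lemma~\ref{lem:linear} gives
\[b\le C\bigl(\delta(E,P)+r+\rho\bigr).\]
For small $r_0$, the last term is absorbed by~\eqref{eq:curve}. Hence $\delta(E,P)^2\ge cb^2-r^2$, and~\eqref{eq:r} yields
\[\Delta_E\psi\ge a\,\Delta_E\rho+b\,\Delta_Er-C\kappa\ge c\Bigl(a+\frac{b^3}{r}\Bigr)-Cb-C\kappa.\]
If $b$ is below a fixed small constant, then $ca-Cb\ge c/2$. Otherwise, $cb^3/(2r)\ge C+c/2$ once $r_0$ is small. In both cases,
\[\Delta_E\psi\ge\frac c2\Bigl(1+\frac{b^3}{r}\Bigr)-C\kappa,\]
which is positive if $\mu<c/(2C)$.

Thus a global defining function $\psi$ of $W'$ satisfies $\Delta_E\psi>0$ for all complex $q$-planes tangent to $\partial W'$. By compactness, after replacing $\psi$ with $e^{\lambda\psi}-1$ for large $\lambda$, it is hyper-$q$-convex near $\partial W'$.

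It remains to treat the interior. Choose a smooth function $\chi\ge0$ which vanishes near $W$ and equals one near those points of $M$ where $\rho$ is not hyper-$q$-convex. Put $u=\rho+m\chi r^2$. Along $M$,
\[\Delta_Eu\ge\Delta_E\rho+2m\chi\,\delta(E,TM)^2.\]
By (A1), for large $m$ the function $u$ is hyper-$q$-convex on a neighbourhood of $W\cup M$. This neighbourhood is independent of $r_0$, so we may assume that it contains $W'$.

Choose $m'>\max_{W'}u+2$, and let $\rho'$ be a regularized maximum of $u-m'$ and $\lambda\psi$ on $W'$. For large $\lambda$, it equals $u-m'$ outside a thin collar of $\partial W'$ on which $\psi$ is hyper-$q$-convex. It equals $\lambda\psi$ near $\partial W'$, and we extend it by this function. Then $\rho'$ is a hyper-$q$-convex defining function of $W'$. Since $\rho'\ge\rho-m'$ on $W'$, with equality on $K$, it preserves $K$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:domain}}

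\begin{proposition}\label{prop:step}
Let $W$ and $K$ be as in Section~\ref{sec:model}. Let $W^+\subset X$ be obtained from $W$ by adding a collar and at most one handle, of index $j\le k$. Then a compactly supported isotopy of $X$, fixed on $K$, takes $W^+$ to a hyper-$q$-complete domain which preserves $K$.
\end{proposition}

\begin{proof}
A collar can be pushed back to $W$. A handle of index zero can be shrunk to a small coordinate ball, with a strictly plurisubharmonic defining function of small absolute value.

If $j\ge1$, thicken the core of the handle to $D$, and apply Lemma~\ref{lem:insert} when $j=k$. By Lemma~\ref{lem:formal} and Propositions~\ref{prop:horizontal} and~\ref{prop:regular}, an isotopy fixed on $K$ makes $D$ regular and leaves the model unchanged near $\Sigma$. The image of $W$ is hyper-$q$-complete and preserves $K$. The core is now admissible, and Proposition~\ref{prop:handle} gives a domain $W'$. Both $W'$ and the image of $W^+$ arise from the same domain by adding a handle with the same core. By uniqueness of collars and tubular neighbourhoods, they are isotopic relative to $K$.
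\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Clearly (ii) implies (iii). For (iii)$\Rightarrow$(i), perturb a $q$-convex exhaustion to a Morse function. If its Hessian at a critical point is negative definite on $P$, then by~\eqref{eq:hess} its Levi form is negative definite on $P\cap JP$. Hence $\dim_\R P-n\le q-1$.

Assume (i). We may take the critical values to be distinct. Exhaust $X$ by regular sublevel sets $\varnothing=X_0\subset X_1\subset\cdots$, with at most one critical point between consecutive levels. We construct diffeomorphisms $f_i$ of $X$, starting from the identity, such that $W_i=f_i(X_i)$ has a hyper-$q$-convex defining function $\rho_i$. Start with $K_0=\varnothing$. For $i\ge1$, choose a sublevel set $K_i$ of $\rho_i$, at a negative level above that of $K_{i-1}$, whose interior contains $f_i(X_{i-1})\cup K_{i-1}$. Obtain $f_{i+1}$ from $f_i$ by applying Proposition~\ref{prop:step} to $W_i\subset f_i(X_{i+1})$ and $K_i$.

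Perform these isotopies on consecutive time intervals accumulating at $t=1$. The resulting family $F_t$ is eventually stationary on each $f_i^{-1}(K_i)\supset X_{i-1}$. It therefore extends smoothly to $t=1$, and $F_1$ is a diffeomorphism of $X$ onto $\Omega=\bigcup_iK_i$.

After adding constants, the functions $\rho_i|_{K_i}$ fit together to a hyper-$q$-convex function $u$ on $\Omega$. Since each step preserves $K_i$, we have $K_i=\{u\le c_i\}$ for a strictly increasing sequence $c_i$. If $c_i\to\infty$, then $u$ is an exhaustion. If $c_i\to c_\infty<\infty$, then $1/(c_\infty-u)$ is a hyper-$q$-convex exhaustion. This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:domain}]
Necessity was noted in the introduction. For the converse, we use a theorem of Wall \cite[Theorem~3]{Wall}: if $W$ is a compact connected $d$-manifold and $(W,\partial W)$ is $s$-connected, where $s\le d-4$, then $W$ is obtained from a collar of $\partial W$ by attaching handles of index greater than $s$.

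Here $d=2n$ and $s=n-q\le2n-4$. The dual decomposition builds $W$ from the empty set by finitely many handles of index at most $2n-s-1=k$. Applying Proposition~\ref{prop:step} to each of them in turn gives an ambient isotopy of $W$ to a hyper-$q$-complete domain.
\end{proof}

\subsection*{AI Declaration} This paper, including its proofs, was produced by Claude (Anthropic). It has not been checked by a human referee.

\end{document}
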